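\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BE}{\mathbb{E}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\vect}[1]{\boldsymbol{#1}}
\newcommand{\al}{\vect{\alpha}}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{Effective Vinogradov's Mean Value Theorem via Euclid's Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
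We prove the main conjecture in Vinogradov's mean value theorem with constant $\exp(k^{2+o(1)})$, and without $X^\epsilon$, for every $s\neq\frac12k(k+1)$. The exponent $2$ is best possible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For natural numbers $s$ and $k$ let $J_{s,k}(X)$ count the integer solutions of
$$
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j \quad (j=1,\dots,k)
$$
with $0<x_i,y_i\le X$. We write $K=\frac12k(k+1)$ and, given coefficients $|\mathfrak a_n|\le1$,
$$
f(\al)=\sum_{0<n\le X}\mathfrak a_n\,e(\alpha_1n+\dots+\alpha_kn^k), \qquad \al\in\BT^k=(\BR/\BZ)^k.
$$
If all coefficients are $1$, then $J_{s,k}(X)=\int|f|^{2s}$. The main conjecture
\begin{equation}
J_{s,k}(X)\ll_{s,k,\epsilon}X^{\epsilon}\max\{X^s,X^{2s-K}\}
\label{eq:conj}
\end{equation}
was proved by Wooley \cite{Wcubic} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for $k\ge4$. Further proofs are due to Wooley \cite{Wnested} and to Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. For $s>K$ the circle method removes the $\epsilon$. The loss $X^\epsilon$ has since been quantified in degree two \cite{GMW,GLY,Du} and in degree three \cite{Schippa}. None of these works controls the constant as a function of $k$, which is what one needs when the degree grows with $X$.

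The older methods do control it; see Hua \cite{Hua}, Stechkin \cite{Stechkin}, Arkhipov, Chubarikov and Karatsuba \cite{ACK} and Ford \cite{Ford}. They lead to constants $k^{O(k^3)}$, but they reach the exponent $2s-K$ only for $s\gg k^2\log k$. Steiner \cite{Steiner} made a variant of efficient congruencing effective and obtained
\begin{equation}
J_{s,k}(X)\le k^{k^{O(\log k)}}X^{2s-K} \qquad \left(s\ge\tfrac52k^2+k,\ X\ge s^{10}\right).
\label{eq:steiner}
\end{equation}
He also explains why one should expect constants as large as $k^{k^{O(k^2/\epsilon)}}$ from the iterations that approach the critical case $s=K$. In these the scale is multiplied at every step, so that they have to start from a tiny power of $X$.

Our iteration advances by a few $p$-adic digits at a time. Let $f_\tau$ be the part of $f$ belonging to a residue class $\tau$ modulo $p^a$. By orthogonality the ratio $|f_\tau|^2/\sum_\sigma|f_\sigma|^2$, where $\sigma$ runs over the subclasses modulo $p^{a+1}$, has mean value at most $1$. If $f$ is large, then many of these ratios are large. We show that one may multiply together $K$ such ratios for each modulus and still have mean value at most $1$. The classes are arranged according to Euclid's algorithm applied to the $K$ pairs $0\le i<j\le k$. Its subtractive form takes $O(\log^2k)$ steps on average \cite{YK}, and this is the reason that the constant is small. The outcome is a bound for large values.

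\begin{thm}
There is an effectively computable absolute constant $C$ such that the following holds with $\omega=\exp(C(\log\log k)^4)$. For $k\ge4$, $X\ge1$, $\lambda\ge1$ and all $|\mathfrak a_n|\le1$ we have
$$
\meas\{\al\in\BT^k:|f(\al)|^2>\lambda X\}\le(\log3\lambda)^{k^2\omega}\lambda^{-K}.
$$
\label{thm:large}
\end{thm}

Integrating this, and using the Hardy--Littlewood method when $s>K$, gives our main result.

\begin{thm}
Let $k\ge4$, $s\in\BN$ and $X\ge1$. With $\omega=k^{o(1)}$ of the same shape we have
$$
J_{s,k}(X)\le e^{k^2\omega}\max\{X^s,X^{2s-K}\} \qquad (s\ne K),
$$
as well as $J_{K,k}(X)\le(\log3X)^{k^2\omega}X^K$.
\label{thm:main}
\end{thm}

Thus the range in \eqref{eq:steiner} extends to all $s>K$, while the constant drops to $\exp(k^{2+o(1)})$. For large $k$ this is also smaller than the classical constants $k^{O(k^3)}$. The asymptotic formula of \cite{Steiner} improves in the same way; see Theorem \ref{thm:asym}.

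The exponent $2$ cannot be lowered. The first $k$ power sums are determined by the sums $\sum_i\binom{x_i}{j}$, and for integers $X\ge k$ the $j$-th of these takes at most $2sX^j/j!$ values. Cauchy--Schwarz therefore gives, for $s\le e^k$,
$$
J_{s,k}(X)\ge(2s)^{-k}\Bigl(\prod_{j=1}^kj!\Bigr)X^{2s-K}=\exp\left(\tfrac12k^2\log k+O(k^2)\right)X^{2s-K}.
$$
One may hope that Theorem \ref{thm:main} holds with $\omega=O(\log k)$ and without the logarithm at $s=K$. We prove neither, and we have not computed $C$. The degree $k=3$ is left out because of Lemma \ref{lem:family}; for $s>K$ it is covered by \cite{Wcubic}.

Several ingredients come from earlier work. The use of distinct residue classes goes back to Linnik \cite{Linnik}, and Lemma \ref{lem:peel} is a form of the transversality used in \cite{Wnested,GLYZ}. The distinction between broad and narrow is due to Bourgain and Guth \cite{BG}. The removal of the largest terms and the variance bound in Section \ref{sec:final} are modelled on Guth, Maldague and Wang \cite{GMW} and on the $p$-adic version \cite{GLY} of their argument. Entropy has recently been applied to decoupling for the paraboloid in \cite{LX,OR}. We do not use \eqref{eq:conj} or any decoupling theorem.

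\section{Notation}

From now on $k\ge4$, and all implied constants are absolute and effective. The letter $\omega$ stands for $\exp(C(\log\log k)^4)$, where $C$ may increase from one occurrence to the next. We put $L=\lceil C_0\log k\rceil$ with a large absolute constant $C_0$. Until $C_0$ is fixed in the proof of Proposition \ref{prop:final}, no implied constant depends on it.

Let $B\in\BN$, let $H=(kB)^{10}$ and let $p\ge(BH)^{2L^2}$ be a prime. A \emph{class of level $a$} is a residue class modulo $p^a$, and its \emph{children} are its subclasses of level $a+1$. For classes $\theta$ of level $B$ we set
$$
F_\theta=p^B|f_\theta|^2/X,\qquad g=p^{-B}\sum_\theta F_\theta .
$$

A \emph{diagram} $Y$ is a subset of $Y_\infty=\{1,\dots,k\}\times\BN_0$ which is closed under decreasing either coordinate, and which is finite or equal to $Y_\infty$. Its elements $(j,i)$ are called \emph{cells}. It has row lengths $r_0\ge r_1\ge\dots$, column heights $h_1\ge\dots\ge h_k$, width $r(Y)=r_0$ and height $h(Y)=h_1$. We write $r\times h$ for the rectangle of width $r$ and height $h$. For $u\in\BN$ let $Y^{<u}$ consist of the lowest $u$ rows, let $Y^{\ge u}$ be the rest moved down by $u$, and let $uY$ arise by repeating every row $u$ times. For $l\ge0$ we define the diagrams
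$$
Y[u,l]=\bigl\{(j,i)\in Y_\infty:\bigl(j+l(j+\lfloor i/u\rfloor),\,i+(j-1)u\bigr)\in Y\bigr\},\qquad Y_{u,l}=Y^{\ge u}[u,l].
$$
They increase with $Y$, decrease with $l$, are finite for $l\ge1$ and are empty for $l\ge k$. Note that $(uY)[u,l]=u(Y[1,l])$.

Let $\CP$ be the space of polynomials in $\BQ_p[x]$ of degree at most $k$, modulo constants. It acts on $\BT^k$: we obtain $\al+P$ by adding the coefficient of $x^j$ to $\alpha_j$, using $\BQ_p/\BZ_p=\BZ[1/p]/\BZ$. Every $\BZ_p$-lattice in $\CP$ acts through a finite group, so functions can be averaged over it. For a class $\tau$ of level $a$ choose $\xi\in\tau$, let $y=(x-\xi)/p^a$ and put
$$
\CL_\tau(m)=\bigoplus_{j=1}^kp^{a-m}y^j\BZ_p \qquad (m\ge a).
$$
This lattice does not depend on $\xi$. It grows when $m$ increases and when $\tau$ is replaced by a subclass. A polynomial in $\CL_\tau(a)$ is constant on $\tau$ modulo $\BZ_p$.

Let $G\supseteq\CL_\tau(m)$ be a lattice. Its $i$-th \emph{row space} is the image of $G\cap\CL_\tau(m+i+1)$ in $\CL_\tau(m+i+1)/\CL_\tau(m+i)$, regarded as a space of polynomials in $\BF_p[y]$ modulo constants. We say that $G$ has \emph{shape $Y$ over $(\tau,m)$} if, for every $i\ge0$, this space consists of the polynomials of degree at most $r_i$. Comparing indices, one sees that this is equivalent to
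\begin{equation}
G=\bigoplus_{j=1}^kp^{a-m-h_j}Q_j\BZ_p\quad\text{for some }Q_j\in\BZ_p[y]\text{ with }Q_j\equiv y^j \pmod p.
\label{eq:shape}
\end{equation}
A \emph{$Y$-test over $(\tau,m)$} is a measurable $\CL_\tau(m)$-invariant function $M\colon\BT^k\to[0,\infty)$ whose average over any lattice of shape $Y$ is everywhere at most $1$. For $Y=Y_\infty$ we take $G=\CP$, and averaging over it means integrating over $\BT^k$.

Next we decompose $f$. A \emph{type} is a vector $(\epsilon_0,\dots,\epsilon_{B-1})\in\{0,\dots,H\}^B$. Given a type, put $\phi_\theta=f_\theta$ at level $B$. If $\tau$ has level $a<B$, list its children $\sigma_1,\dots,\sigma_p$ in order of decreasing $|\phi_\sigma(\al)|$, breaking ties by a fixed order, and put
$$
\phi_\tau=\phi_{\sigma_{\epsilon_a}}\quad\text{if }\epsilon_a\ne0,\qquad\quad\phi_\tau=\sum_{i>H}\phi_{\sigma_i}\quad\text{if }\epsilon_a=0.
$$
Then $f$ is the sum of the functions $\phi=\phi_{\BZ}$ over all types. By induction, for $P\in\CL_\tau(a)$ without constant term,
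\begin{equation}
\phi_\tau(\al+P)=e(P(\xi))\,\phi_\tau(\al).
\label{eq:equiv}
\end{equation}
The levels in $\CN=\{a<B:\epsilon_a\ne0\}$ are \emph{narrow}, and all other $a\in\BN_0$ are \emph{broad}. A \emph{run} is a maximal set of consecutive narrow levels. Let $N=|\CN|$, and let $N(t)$ be the number of levels lying in runs of length greater than $t$.

To each class $\tau$ of level $a$ we attach a function $R_\tau$ and a probability distribution $w$ on its children, both depending on $\al$. If $a<B$ is broad, put
$$
z_\sigma=\min\{|\phi_\sigma|,|\phi_{\sigma_H}|\}^2,\qquad w(\sigma)=\frac{z_\sigma}{\sum_{\sigma'}z_{\sigma'}},\qquad R_\tau=\frac{|\phi_\tau|^2}{\sum_{\sigma'}z_{\sigma'}},
$$
with $w$ uniform and $R_\tau=0$ if the denominator vanishes. If $a$ is narrow, let $w$ be the point mass at $\sigma_{\epsilon_a}$ and $R_\tau=1$. If $a\ge B$, let $w$ be uniform and $R_\tau=1$. Then $R_\tau\le p$, we have $w\le1/H$ at broad levels, and
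\begin{equation}
|\phi_\tau|^2w(\sigma)\le R_\tau|\phi_\sigma|^2 \qquad (a<B).
\label{eq:onelevel}
\end{equation}

Fix a type for which $\phi$ is not almost everywhere zero on $\{g\le2\}$. Let $\al$ be random with density $\rho$ proportional to $|\phi|^{2K}1_{g\le2}$. Given $\al$, choose classes $\BZ=\tau_0\supset\tau_1\supset\dots$ successively according to $w$. We define
$$
\mu_a=\max\{0,\BE\log_pR_{\tau_a}\},\qquad\kappa_a=\BE\log_p\bigl(p\,w(\tau_{a+1})\bigr).
$$
Both lie in $[0,1]$ and vanish for $a\ge B$. At narrow levels $\mu_a=0$ and $\kappa_a=1$. Let $w^m$ be the conditional distribution of $\tau_{a+1}$ given only $\tau_a$ and the orbit $\al+\CL_{\tau_a}(m)$, and let
$$
\kappa_a(m)=\BE\log_p\bigl(p\,w^m(\tau_{a+1})\bigr).
$$
Again $w^m\le1/H$ at broad levels. We take $w^\infty$ to be uniform and $\kappa_a(\infty)=0$. Since conditioning does not increase entropy, $\kappa_a(m)$ is non-increasing in $m$ and $0\le\kappa_a(m)\le\kappa_a$.

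The quantity we shall iterate is
$$
V_a^m(Y)=\sup\BE\log_pM_{\tau_a}(\al),
$$
where the supremum is over all choices of a $Y$-test $M_\tau$ over $(\tau,m)$ for each class $\tau$ of level $a$. It is finite because $\rho$ is bounded, and non-negative because $1$ is a test. Lastly we set
$$
D_0=\BE\log_p\rho,\qquad D_1=V_B^B(Y_\infty),\qquad\Sigma=\sum_{a<B}\kappa_a(B),\qquad\Delta=\frac{D_0-D_1}{K}-\sum_a(\mu_a-\kappa_a).
$$

\section{Outline of the Proof}

Multiplying \eqref{eq:onelevel} along $\tau_0,\dots,\tau_B$ gives
\begin{equation}
\BE\log_p(|\phi|^2/X)\le\sum_a(\mu_a-\kappa_a)+\BE\log_pF_{\tau_B}.
\label{eq:chain}
\end{equation}
A lower bound for $\Delta$ therefore yields an upper bound for the $2K$-th moment of $\phi$. Our goal is
\begin{equation}
\Delta\ge L^{-2}N+\gamma\Sigma-\omega
\label{eq:goal}
\end{equation}
with an absolute constant $0<\gamma\le\frac12$. The first term allows us to sum over the types, and the second will make the final bound independent of $X$.

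Suppose for a moment that all levels are broad and all $\kappa_a$ vanish. The propositions of Section \ref{sec:core} then give, up to a negligible error,
$$
V_a^{a+1}(Y)\ge r(Y)\mu_{a+1}+\sum_lV_{a+1}^{a+2}(Y_{1,l}).
$$
There is a finite family $\CY$, containing $Y_\infty$, which is reproduced by $Y\mapsto(Y_{1,l})_l$. Its widths add up to $K$, and its finite members have $O(KL^2)$ cells in total. Summing over $\CY$ and over $a$ gives $\Delta\ge-O(L^2)$.

At a narrow level only the term $l=0$ is available. We deal with this in two ways. In Proposition \ref{prop:first} we take long steps of fixed length, which rarely end in a short run. This gains a constant for every narrow level, but loses $O(L)$ for every level in a longer run. In Proposition \ref{prop:second} we step from one broad level to the next and average over $m$. This gains on long runs, is almost neutral on short ones, and loses only $O(\log^2L)$ per level on those in between. A linear combination of the two and the pigeonhole principle then give \eqref{eq:goal}.

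\section{Preliminaries}

The first lemma explains the definition of $Y[u,l]$.

\begin{lem}
Let $\tau$ have level $a$, let $m\ge a+u$, and let $\sigma_0,\dots,\sigma_{n-1}\subset\tau$ be classes of level $a+u$ lying in distinct children of $\tau$. Let $G_0$ have shape $Y$ over $(\tau,m)$ and put $G_{l+1}=G_l\cap\CL_{\sigma_l}(m)$. Then for $l<n$ the group $G_l+\CL_{\sigma_l}(m)$ has shape $Y[u,l]$ over $(\sigma_l,m)$. If this diagram is finite, then $G_l\subseteq\CL_\tau(m+h(Y[u,l]))$.
\label{lem:peel}
\end{lem}

\begin{proof}
Let $y_l\in\BF_p$ be the value of $y$ on $\sigma_l$ and let $d_i=1+\lfloor i/u\rfloor$. We show along the way, by induction on $l$, that the $i$-th row space of $G_l$ is
$$
W_i=\Bigl\{Q:\deg Q\le r_i,\ \prod_{l'<l}(y-y_{l'})^{d_i}\text{ divides }Q'\Bigr\}.
$$
As $p>k$, this space has dimension $n_i=\max\{0,r_i-ld_i\}$. Choose $\xi\in\sigma_l$, so that $y_l=0$. The derivative of a non-zero element of $W_i$ vanishes at $0$ to order less than $n_i$. Hence the coefficients of $y,\dots,y^{n_i}$ are coordinates on $W_i$.

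Let $\tilde h_j$ be the number of $i$ with $n_i\ge j$. By Nakayama's lemma there are $Q_j\in y^j+y^{j+1}\BZ_p[y]$ with $p^{a-m-\tilde h_j}Q_j\in G_l$. Comparing indices in the first case and using triangularity in the second, we find
$$
G_l=\bigoplus_jp^{a-m-\tilde h_j}Q_j\BZ_p,\qquad\CL_{\sigma_l}(m)=\bigoplus_jp^{a-m-(j-1)u}Q_j\BZ_p.
$$
(If $G_l=\CP$, take $Q_j=y^j$ and $\tilde h_j=\infty$.) In the coordinate $\tilde y=y/p^u$ of $\sigma_l$ we have $p^{-uj}Q_j\equiv\tilde y^j\pmod p$. By \eqref{eq:shape} the sum of the two groups has the shape with column heights $\max\{0,\tilde h_j-(j-1)u\}$, and this is $Y[u,l]$. Its height is $\tilde h_1$, which gives the inclusion. The $i$-th row space of the intersection is spanned by the $Q_j$ with $d_i<j\le n_i$. It thus consists of those $Q\in W_i$ for which $y^{d_i}$ divides $Q'$, and the induction is complete.
\end{proof}

Replacing $Y$ by its \emph{offspring}, the non-empty diagrams $Y_{u,l}$, will be called a \emph{$u$-step}. It can be followed cell by cell. Let $(j,i)\in Y$ and $d=\lfloor i/u\rfloor$. If $d=0$, the cell disappears, and we say it is \emph{spent}. Otherwise write $j=ld+j'$ with $1\le j'\le d$; the cell becomes $(j',i-uj')\in Y_{u,l}$. Every cell of the offspring arises exactly once in this way.

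If $l\ge1$ we say that the cell is \emph{moved}, with \emph{flight} $i/j'$. A cell is spent or moved precisely when $i<uj$, so this happens to at most $u\,r(Y)^2$ cells. A move at least halves $j$, so no cell is moved more than $L$ times. We think of a $u$-step as lasting $u$ levels. After a move the second coordinate drops by $j'$ per level. Hence the flight bounds the number of levels from the start of that step to the start of the step in which the cell is next moved or spent.

\begin{lem}
Suppose that a $u$-step moves $n$ cells of $Y$, and let $Z\ge2$. Then at most $4n/Z$ flights exceed $Zu$, and the others add up to $O(nu\log Z)$. No flight exceeds $ku$, so all flights add up to $O(nuL)$.
\label{lem:flight}
\end{lem}

\begin{proof}
Put $d_i=\lfloor i/u\rfloor$. The rows containing moved cells are those with $r_i>d_i\ge1$. They form an interval $u\le i\le i^*$ with $i^*<ku$, and $n=\sum(r_i-d_i)$. In this interval $r_i\ge d_{i^*}+1\ge d_i+d_{i^*+u-i}$. Summing gives $\sum d_i\le n$, whence $\sum r_i\le2n$. A flight exceeding $Zu$ requires $j'<2d_i/Z$, and there are at most $r_i/d_i$ values of $l\ge1$ in row $i$. This row thus has at most $2r_i/Z$ such flights, which proves the first claim. The rest follows by integration.
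\end{proof}

Let $\Lambda(j,i)$ be the number of $1$-steps which bring $(j,i)$ to the bottom row. Then
\begin{equation}
\Lambda(j,i)=\lfloor i/j\rfloor+\Lambda(j,i\bmod j),\qquad\sum_{0\le i<j\le r}\Lambda(j,i)\ll r^2L^2\quad(r\le k).
\label{eq:life}
\end{equation}
For the second statement apply Lemma \ref{lem:flight} to the strip of width $r$ and to its finite descendants, noting that the cells in question make at most $r^2L$ moves.

Let $\CY$ be the family, with multiplicities, consisting of $Y_\infty$, its finite offspring under a $1$-step, and all their descendants under further $1$-steps. The offspring of all members of $\CY$ form the family $\CY$ again.

\begin{lem}
Let $\nu=|\CY|$ and let $\nu_2$ be the number of members of width $2$. Then
$$
\sum_{Y\in\CY}r(Y)=K,\qquad\sum_{Y\in\CY}r(Y)^2\ll KL,\qquad\sum_{Y\in\CY\setminus\{Y_\infty\}}|Y|\ll KL^2,\qquad K-\nu\ge\nu_2\gg K.
$$
\label{lem:family}
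\end{lem}

\begin{proof}
A $1$-step preserves $\gcd(j,i)$. The cells in the bottom rows of the members of $\CY$ therefore correspond to the $K$ pairs $0\le i<j\le k$, where $(j,i)$ ends in column $\gcd(j,i)$. So exactly $\Phi(k/d)$ members have width at least $d$, where $\Phi(x)=\sum_{n\le x}\varphi(n)\le x^2$. This gives the first two statements and $K-\nu\ge\nu_2$. The third is \eqref{eq:life} with $r=k$. Finally $\nu_2=\Phi(k/2)-\Phi(k/3)$ is positive for $k\ge4$, and $\Phi(x)=3x^2/\pi^2+O(x\log2x)$.
\end{proof}

\section{Core Propositions}
\label{sec:core}

We begin with the rules that involve a single level.

\begin{prop}
Let $m\ge a\ge0$ and $u\ge1$.
\begin{enumerate}
\item[(i)] If $Y\subseteq Y'$ are finite, then $V_a^m(Y)\le V_a^m(Y')\le V_a^m(Y)+|Y'\setminus Y|$. Every $Y$-test is bounded by $p^{|Y|}$.
\item[(ii)] $V_a^m(Y)\ge V_a^m(Y^{<u})+V_a^{m+u}(Y^{\ge u})$.
\item[(iii)] $V_a^a(1\times1)\ge\mu_a$ and $V_a^a(2\times1)\ge2\mu_a-\frac12$.
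\end{enumerate}
\label{prop:rules}
\end{prop}

\begin{proof}
By \eqref{eq:shape}, a lattice of shape $Y'$ contains one of shape $Y$, and a lattice of shape $Y$ has index $p^{|Y'\setminus Y|}$ in one of shape $Y'$. This gives (i).

For (ii) multiply two tests. If $G$ has shape $Y$, average first over $G\cap\CL_\tau(m+u)$, which has shape $Y^{<u}$ and fixes the second factor. Then use that $G+\CL_\tau(m+u)$ has shape $Y^{\ge u}$ over $(\tau,m+u)$.

In (iii) we may assume that $a<B$ is broad. By \eqref{eq:equiv}, the polynomial $(c_1y+c_2y^2)/p$ fixes every $|\phi_\sigma|$ with $\sigma$ a child of $\tau$. Up to a common factor it multiplies $\phi_\sigma$ by $e((c_1y_\sigma+c_2y_\sigma^2)/p)$, where the $y_\sigma\in\BF_p$ are distinct. By orthogonality the average of $|\phi_\tau|^2$ over $c_1$ is at most $\sum z_\sigma$, and the average of $|\phi_\tau|^4$ over $c_1,c_2$ is at most $2(\sum z_\sigma)^2$. Hence $R_\tau$ and $R_\tau^2/2$ are tests of the required kinds.
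\end{proof}

The next proposition distributes a diagram among several subclasses. Its cost comes from guessing which subclasses to use.

\begin{prop}
Let $u\ge1$, $m\ge a+u$ and $1\le n\le k$. If $n\ge2$, assume that $a$ is broad. With $m_l=m+h(Y[u,l])$ we have
$$
V_a^m(Y)\ge\sum_{l<n}\Bigl(V_{a+u}^m(Y[u,l])-\sum_{c=a}^{a+u-1}\bigl(\kappa_c(m)-\kappa_c(m_l)\bigr)\Bigr)-O(k^4u/H).
$$
\label{prop:split}
\end{prop}

\begin{proof}
Let $\tau$ have level $a$. For $\sigma\subset\tau$ of level $a+u$ let $\pi^{m'}(\sigma)$ be the product of the probabilities $w^{m'}$ along the path from $\tau$ to $\sigma$. This is a probability distribution in $\sigma$, and it is $\CL_\tau(m')$-invariant as a function of $\al$. Take $Y[u,l]$-tests $M_{l,\sigma}$ over $(\sigma,m)$ and set
$$
M_\tau=\frac{p}{p+1}\sum_{\sigma_0,\dots,\sigma_{n-1}}\eta(\vect\sigma)\prod_{l<n}\pi^{m_l}(\sigma_l)M_{l,\sigma_l}.
$$
Here $\eta(\vect\sigma)=1$ if the $\sigma_l$ lie in distinct children of $\tau$, and $\eta(\vect\sigma)=p^{-k^2u-1}$ otherwise.

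We claim that $M_\tau$ is a $Y$-test. It is $\CL_\tau(m)$-invariant. Let $G_0$ have shape $Y$, consider the tuples with $\eta=1$, and define $G_l$ as in Lemma \ref{lem:peel}. The group $G_l$ depends only on $\sigma_0,\dots,\sigma_{l-1}$. It fixes $\pi^{m_l}$ and all factors of index less than $l$, and the average of $M_{l,\sigma_l}$ over it is at most $1$. For $l=n-1,\dots,0$ in turn, we average over $G_l$ and then sum over $\sigma_l$. This shows that these tuples contribute at most $1$ to the average of the sum. For the remaining tuples we use $\sum_{l\ge1}|Y[u,l]|\le k^2u$ and Proposition \ref{prop:rules}(i) to bound their sum by $p^{-1}\sum_\sigma\pi^{m_0}(\sigma)M_{0,\sigma}$. This has average at most $1/p$, and the claim follows.

Given $\al$ and $\tau_a$, draw $\sigma_0,\dots,\sigma_{n-1}$ independently from $\pi^m$. Jensen's inequality gives
$$
\BE\log_pM_{\tau_a}\ge\BE\log_p\eta(\vect\sigma)+\sum_{l<n}\Bigl(\BE\log_pM_{l,\sigma_l}-\BE\log_p\frac{\pi^m(\sigma_l)}{\pi^{m_l}(\sigma_l)}\Bigr)-\frac1p.
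$$
The event $\eta\ne1$ has probability at most $k^2/H$, so the first term is $O(k^4u/H)$. Let $\tau_c'$ be the class of level $c$ containing $\sigma_l$. We claim that for $a\le c<a+u$ the pair $(\tau'_{c+1},\al+\CL_{\tau'_c}(m))$ has the same law as $(\tau_{c+1},\al+\CL_{\tau_c}(m))$. This follows by induction from the definition of $w^m$, since the orbit under $\CL_{\tau_c}(m)$ determines the orbit under the larger lattice $\CL_{\tau_{c+1}}(m)$. Consequently the two expectations in the bracket equal $\BE\log_pM_{l,\tau_{a+u}}$ and $\sum_c(\kappa_c(m)-\kappa_c(m_l))$.
\end{proof}

In each iteration of Section \ref{sec:iter} this proposition is applied $O(k^2B^3)$ times, always with $u\ll B$. The error terms add up to $O(1)$, and we omit them from now on. For $m>a$ put
$$
v(a,m)=\max\Bigl\{0,\ \mu_m-\sum_{c=a}^{m-1}\bigl(\kappa_c(m)-\kappa_c(m+1)\bigr)\Bigr\}\in[0,1].
$$

\begin{cor}
We have
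\begin{align}
V_a^m(r\times1)&\ge r\,v(a,m)&&\text{if $m>a$, and $a$ is broad or $r=1$},\label{eq:row}\\
V_a^m(Y)&\ge V_{a+u}^m(Y)-u\,r(Y)^2&&\text{if }m\ge a+u,\label{eq:wait}\\
D_0+a\ge V_a^m(Y_\infty)&\ge D_1-(B-a)&&\text{if }a\le m\le B.\label{eq:ends}
\end{align}
In particular $\Delta\ge-O(B)$.
\end{cor}

\begin{proof}
For \eqref{eq:row} take $u=m-a$ and $n=r$. Each piece is a single cell, and Proposition \ref{prop:rules}(iii) applies. For \eqref{eq:wait} take $n=1$ and note that $Y[u,0]$ lacks at most $u\binom{r(Y)}2$ cells of $Y$. For \eqref{eq:ends} take $n=1$ as well, and use $V_0^m(Y_\infty)\le D_0$, which is Gibbs' inequality, and $V_a^m(Y_\infty)\ge V_a^B(Y_\infty)$.
\end{proof}

Our last proposition treats rectangles. Those of width $2$ produce a gain at narrow levels. For an even integer $T\ge4$ let $\delta(a)=0$ if $a$ is broad, and otherwise let $\delta(a)$ be the minimum of $T$ and the length of the run containing $a$. Let $\chi(i)$ be $1$ for $0<i<T/2$, be $-1$ for $T/2<i<T$, and be $0$ otherwise.

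\begin{prop}
Put $m^*=a+T+1$ and $\psi_c=\mu_{c+1}-\kappa_c+\kappa_c(m^*)$. With sums over $a\le c<a+T$ we have
\begin{align*}
V_a^{a+1}(r\times T)&\ge r\sum_c\psi_c-O(r^2\delta(a)),\\
V_a^{a+1}(2\times T)&\ge\sum_c(2+\chi(c-a))\psi_c+\sum_{\substack{c\in\CN\\\chi(c-a)=1}}\bigl(\tfrac12-\kappa_c(m^*)\bigr)-O\bigl(\delta(a)+\delta(a+\tfrac T2)\bigr).
\end{align*}
\label{prop:rect}
\end{prop}

\begin{proof}
Note that $|\psi_c|\le1$. Let $a\le b<a+T$, and suppose that $b$ is broad or $r=1$. Cutting into rows and using \eqref{eq:row}, we get
\begin{equation}
V_b^{b+1}(r\times(a+T-b))\ge r\sum_{b<m<m^*}v(b,m)\ge r\sum_{b\le c<a+T}\psi_c.
\label{eq:thin}
\end{equation}
The first claim is trivial if $\delta(a)=T$. Otherwise let $b\le a+\delta(a)$ be the first broad level from $a$ on. Remove the lowest $b-a$ rows, pass to level $b$ by \eqref{eq:wait}, and apply \eqref{eq:thin}.

For the second claim we may assume $\delta(a)+\delta(a+T/2)<T/2$. Let $Y(b,m)$ have two columns, of heights $m^*-m$ and $m^*-m-(b-a)$, and write $A(b)=V_b^{b+1}(Y(b,b+1))$. We show that consecutive broad levels $b<b'$ in $[a,a+T/2]$ satisfy
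\begin{equation}
A(b)\ge A(b')+2\psi_b+\psi_{b'}+\sum_{b<c<b'}\bigl(3\psi_c+\tfrac12-\kappa_c(m^*)\bigr).
\label{eq:two}
\end{equation}

If $b'=b+1$, the bottom row gives $2v(b,b+1)$. Apply Proposition \ref{prop:split} with $u=1$ and $n=2$ to the rest. The cost is at most $2(\kappa_b(b+2)-\kappa_b(m^*))$. The first piece gives $A(b')$. The second is non-empty and gives at least $v(b',b'+1)\ge\psi_{b'}$. This proves \eqref{eq:two}.

If $u=b'-b\ge2$, use $A(b)\ge V_b^{b'}(Y(b,b'))$ and Proposition \ref{prop:split} with this $u$ and $n=2$. The first piece is $Y(b',b')$, which has width $2$. By Proposition \ref{prop:rules} it gives at least $2\mu_{b'}-\frac12+A(b')$. The second piece contains $1\times2$ and gives at least $\mu_{b'}+\psi_{b'}$. Hence
$$
A(b)\ge A(b')+\psi_{b'}+3\mu_{b'}-\tfrac12-2\sum_{b\le c<b'}\bigl(\kappa_c-\kappa_c(m^*)\bigr).
$$
This implies \eqref{eq:two}, because $\mu_c=0$ and $\kappa_c=1$ for $b<c<b'$.

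Now sum \eqref{eq:two} from the first broad level $b_0$ to the last broad level $b_1$ in $[a,a+T/2]$. As before $V_a^{a+1}(2\times T)\ge A(b_0)-4\delta(a)$, and $A(b_1)\ge\sum_{b_1\le c<a+T}\psi_c$ by \eqref{eq:thin}. Since $b_0-a\le\delta(a)$ and $a+T/2-b_1\le\delta(a+T/2)$, the claim follows.
\end{proof}

\section{Iterative Process}
\label{sec:iter}

Below, $\gamma_1$ and $\gamma_2$ are positive absolute constants. The first iteration uses steps of fixed length.

\begin{prop}
For every $t\in\BN$ we have $\Delta\ge\gamma_1N-O(LN(t)+tL^4)$.
\label{prop:first}
\end{prop}

\begin{proof}
Let $T=2tL^2$. As $\Delta\ge-O(B)$ and $N\le B$, we may assume $B>T$. Keep the notation of Proposition \ref{prop:rect}. We claim that for $Y\in\CY$ of width $r$,
\begin{equation}
V_a^{m^*}(TY^{\ge1})\ge\sum_{l:\,Y_{1,l}\ne\emptyset}\Bigl(V_{a+T}^{m^*}(TY_{1,l})-\sum_c\kappa_c(m^*)\Bigr)-O(r^2\delta(a)).
\label{eq:block}
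\end{equation}
Recall that $\sum_{l\ge1}|Y_{1,l}|\le r^2$. If $\delta(a)=T$, the terms with $l\ge1$ are absorbed by the error, and Proposition \ref{prop:split} with $n=1$ suffices. Otherwise pass by \eqref{eq:wait} to the first broad level $b\ge a$, and apply Proposition \ref{prop:split} with $u=a+T-b$. The piece with $l=0$ contains $TY_{1,0}$, and the others contain $uY_{1,l}$. By Proposition \ref{prop:rules}(i), replacing the latter by $TY_{1,l}$ costs at most $r^2\delta(a)$. This proves \eqref{eq:block}.

Put $\Psi(a)=\sum_{Y\in\CY}V_a^{a+1}(TY)$. Cut each $TY$ into $r\times T$ and $TY^{\ge1}$. To the first part apply Proposition \ref{prop:rect}, in its second form when $r=2$, and to the second part apply \eqref{eq:block}. Since $K-\nu\ge\nu_2$, every $\kappa_c(m^*)$ receives a non-negative total coefficient. By Lemma \ref{lem:family} we are left with
\begin{multline*}
\Psi(a)-\Psi(a+T)\ge\sum_{a\le c<a+T}\bigl(K+\nu_2\chi(c-a)\bigr)(\mu_{c+1}-\kappa_c)\\
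+\tfrac12\nu_2\bigl|\CN\cap(a,a+\tfrac T2)\bigr|-O\bigl(KL(\delta(a)+\delta(a+\tfrac T2))\bigr).
\end{multline*}
Sum this over $0\le a<B-T$. By \eqref{eq:ends}, Proposition \ref{prop:rules}(i) and Lemma \ref{lem:family}, the left side is at most $T(D_0-D_1)+O(KT^2L^2)$. On the right we use $\sum_i\chi(i)=0$ and $\sum_a\delta(a)\le tN+TN(t)$. Division by $KT$ gives
$$
\Delta\ge\frac{\nu_2}{8K}N-O\bigl(N/L+LN(t)+TL^2\bigr),
$$
which is enough when $C_0$ is large.
\end{proof}

The second iteration adapts its steps to the runs.

\begin{prop}
For $t\in\BN$ put $N_1=N(t)-N(tL^9)$ and $N_2=N(tL^9)$. Then
$$
\Delta\ge\gamma_2(N_2+\Sigma)-O\bigl(N_1\log^2L+NL^{-2}+tL^8\bigr).
$$
\label{prop:second}
\end{prop}

\begin{proof}
Let $U=tL^3$ and $T=tL^8$. Again we may assume $B>T$. Define
$$
\bar v(a)=\frac1T\sum_{\beta=1}^Tv(a,a+\beta),\qquad\bar\kappa_c=\frac1T\sum_{\beta=1}^T\kappa_c(c+1+\beta).
$$
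From $0\le v(a+1,m)-v(a,m)\le\kappa_a(m)-\kappa_a(m+1)$ we get
\begin{equation}
|\bar v(a+1)-\bar v(a)|\le2/T.
\label{eq:lip}
\end{equation}
Let $\CN^*$ be the set of $c$ for which $c,\dots,c+T$ are all narrow. Bound $v(a,m)$ from below by $0$ if $m$ is narrow, and by the second entry in its definition otherwise. No level $c\in\CN^*$ then occurs, and the sums over $m$ telescope. This yields
\begin{equation}
\sum_a\bar v(a)\ge\sum_a(\mu_a-\kappa_a)+|\CN^*|+\sum_{c\notin\CN^*}\bar\kappa_c-T.
\label{eq:vsum}
\end{equation}

\emph{The process.} Divide the levels $0\le a<B-T$ into \emph{gaps} $[b,b+u)$ by starting a new gap at every broad level. A gap is \emph{long} if it meets a run of length greater than $TL$, \emph{medium} if it meets a run with length in $(t,TL]$, and \emph{short} otherwise. Some gaps are declared to be \emph{cuts}. These are the first gap, the last gap, all long gaps, and each medium gap at which the total length of the medium gaps since the previous cut, itself included, exceeds $U$. There are at most
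\begin{equation}
2+N_2/(TL)+2N_1/U
\label{eq:cuts}
\end{equation}
cuts. Every other gap starts at a broad level and has length at most $U$. Between two consecutive cuts there are at most $L^3$ medium gaps, of total length at most $U$.

Start with $Y_\infty$ at level $0$. At a gap $[b,b+u)$ which is not a cut, apply a $u$-step to all current diagrams. At a cut keep only $(Y_\infty)_{u,0}=Y_\infty$ and \emph{discard} all other cells. We say that the cell $z=(j,i)$ of the initial diagram is \emph{born} at level $\lfloor i/j\rfloor$. It leaves the infinite diagram in the gap containing this level. Exactly $K$ cells are born at each level, and all cells of a finite diagram were born in the same gap.

For $1\le\beta\le T$ give a diagram $Y$ at level $b$ the value $V_b^{b+\beta}(Y)$. Follow the process with Proposition \ref{prop:rules}(ii), \eqref{eq:row} and Proposition \ref{prop:split}, and then average over $\beta$. Together with \eqref{eq:ends} this gives
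\begin{equation}
D_0-D_1\ge(\text{earnings})-(\text{costs})-O(T).
\label{eq:ledger}
\end{equation}
Here a cell $(j,i)$ spent in the gap $[b,b+u)$ earns $\frac1T\sum_\beta v(b,b+\beta+i)\ge\bar v(b)-i/T$. Each offspring $Y$ retained in this gap costs at most
\begin{equation}
\min\Bigl\{\sum_{b\le c<b+u}\bar\kappa_c,\ \frac{u|Y|}T\Bigr\},
\label{eq:cost}
\end{equation}
where the second bound holds because the sum over $\beta$ telescopes and $h(Y)\le|Y|$.

\emph{Comparison with $1$-steps.} If only $1$-steps were made and nothing were discarded, the cell $z$ would earn $\bar v(\Lambda(z))$. By \eqref{eq:life}, the sum of $\bar v(\Lambda(z))$ over the cells born before level $B-T$ is $K\sum_a\bar v(a)+O(KT)$.

Call a cell \emph{irregular} from the first time it is moved or spent in a $u$-step with $u\ge2$, and let $b(z)$ be the level at which this step starts. The cells of a diagram are either all regular or all irregular. The diagram $Y_{u,0}$ is obtained by taking the offspring with $l=0$ in $u$ successive $1$-steps. Hence regular cells are where $1$-steps would have put them, and the regular diagrams at any time form a subfamily of $\CY$.

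The gaps with $u\ge2$ have total length at most $2N$. By Lemma \ref{lem:family} there are thus $O(KLN)$ irregular cells, and \eqref{eq:life} gives
$$
\sum_{z\text{ irregular}}(\Lambda(z)-b(z))\ll(U+L^2)N\sum_{Y\in\CY}r(Y)^2\ll KULN.
$$
From level $b(z)$ on, these cells make $O(KL^2N)$ moves in all. By Lemma \ref{lem:flight} the corresponding flights add up to $O(KUL^3N)$. This also bounds the total time that cells spend in irregular diagrams. Now $UL^3/T=L^{-2}$. By \eqref{eq:lip}, the cells which are not discarded therefore earn at least $\sum_z\bar v(\Lambda(z))-O(KNL^{-2})$, the sum being over these cells. Using the first bound in \eqref{eq:cost} for regular diagrams and the second for irregular ones, we see that the costs are at most $\nu\sum_c\bar\kappa_c+O(KNL^{-2})$.

\emph{The discarded cells.} We claim that at the start $b^*$ of any gap the finite diagrams contain
\begin{equation}
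O(KU\log^2L)
\label{eq:flux}
\end{equation}
cells. All of them were born after the preceding cut, and only this period is considered in the proof of the claim. A cell born in the gap $[b,b+u)$ has \emph{age} $b^*-b$, and its flights add up to at least its age. Consider a collection of flights with the following two properties: those belonging to the $Ku$ cells born in any gap of length $u$ add up to $O(KuA)$, and those belonging to any one cell add up to at most $A'$. By Markov's inequality, the number of cells for which these flights make up at least half of the age is
\begin{equation}
\ll K\int_0^{2A'}\min\{1,A/x\}\,dx\ll KA\log(2+A'/A).
\label{eq:markov}
\end{equation}

By Lemma \ref{lem:flight}, the collection of all flights admits $A=UL^2$ and $A'=kUL$. This gives the preliminary bound $O(KUL^3)$ in place of \eqref{eq:flux}, at the start of every gap. Call a flight exceptional if it starts in a medium gap and exceeds $L^6$ times the length of that gap. By the preliminary bound and Lemma \ref{lem:flight}, there are $O(L^3\cdot L^{-6}\cdot KUL^3)=O(KU)$ exceptional flights. The remaining flights from medium gaps admit $A=U\log L$ and $A'=UL^6$, because these gaps have total length at most $U$. The flights from short gaps admit $A=tL^2$ and $A'=2ktL$. Two more applications of \eqref{eq:markov} prove \eqref{eq:flux}.

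The other discarded cells are those born in a cut. For short and medium cuts there are $O(K(t+N_1))$ of them altogether. For a cell born in a long cut we have $\bar v(\Lambda(z))=0$ unless $\Lambda(z)+T$ lies beyond the run. By \eqref{eq:life} this leaves $O(KT)$ cells for each long cut. With \eqref{eq:cuts} and \eqref{eq:flux} we conclude that
$$
\sum_{z\text{ discarded}}\bar v(\Lambda(z))\ll K\bigl(N_1\log^2L+N_2/L+T\bigr).
$$

\emph{Conclusion.} Insert these estimates and \eqref{eq:vsum} into \eqref{eq:ledger}. As $\bar\kappa_c\le1$, we find
$$
\Delta\ge\Bigl(1-\frac\nu K\Bigr)\Bigl(|\CN^*|+\sum_{c\notin\CN^*}\bar\kappa_c\Bigr)-O\bigl(N_1\log^2L+N_2/L+NL^{-2}+T\bigr).
$$
The first bracket is $\gg1$ by Lemma \ref{lem:family}. The second is at least $|\CN^*|\ge N_2/2$, and it is also at least $\sum_c\bar\kappa_c\ge\Sigma-T$. For large $C_0$ the term $N_2/L$ is absorbed.
\end{proof}

We now combine the two iterations and sum over the types.

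\begin{prop}
There is an absolute constant $0<\gamma\le\frac12$ such that for all $B\in\BN$ and all primes $p\ge(kB)^{22L^2}$ we have
$$
\int_{g\le2}(|f|^2/X)^K\le p^{K\omega}\max_\theta\int F_\theta^{(1-\gamma)K}.
$$
\label{prop:final}
\end{prop}

\begin{proof}
Put $n(t)=N(t)+L^{-3/2}N$. To Proposition \ref{prop:second} add $L^{-3/2}$ times Proposition \ref{prop:first}, the latter with $tL^9$ in place of $t$. For large $C_0$ this gives
$$
(1+L^{-3/2})\Delta\ge\gamma_3\bigl(n(tL^9)+\Sigma\bigr)-O\bigl((n(t)-n(tL^9))\log^2L+tL^{12}\bigr)
$$
with an absolute $\gamma_3>0$. The function $n$ is non-increasing and takes values in $[L^{-3/2}N,2N]$. Hence there is some $t=L^{9i}$ with $i\ll\log^3L$ for which the first error term is at most $\frac12\gamma_3n(tL^9)$. For this $t$ we have $tL^{12}\le\exp(O(\log^4L))$. Fixing $C_0$ large enough, we obtain \eqref{eq:goal}.

Let $I$ be the maximum in the statement. The functions $F_\theta^{(1-\gamma)K}/I$ are $Y_\infty$-tests, so
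$$
D_1\ge(1-\gamma)K\,\BE\log_pF_{\tau_B}-\log_pI.
$$
The distribution on the children $\sigma$ of $\tau$ which is proportional to $\sum_{\theta\subseteq\sigma}F_\theta$ is $\CL_\tau(B)$-invariant. Comparing it with $w^B$ by Gibbs' inequality and summing over the levels, we get
$$
\Sigma\ge\BE\log_p(F_{\tau_B}/g)\ge\BE\log_pF_{\tau_B}-1.
$$
By the definition of $\rho$,
$$
D_0=K\,\BE\log_p(|\phi|^2/X)-\log_p\int_{g\le2}(|\phi|^2/X)^K.
$$
Inserting these three relations and \eqref{eq:chain} into \eqref{eq:goal} gives
$$
\int_{g\le2}(|\phi|^2/X)^K\le p^{K\omega-KN/L^2}I.
$$
The proposition now follows from Minkowski's inequality in $L^{2K}$, since the sum of $p^{-N/(2L^2)}$ over all types is $(1+Hp^{-1/(2L^2)})^B\le(1+1/B)^B\le3$.
\end{proof}

\section{Final Upper Bounds}
\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We may assume $X\in\BN$. Let $S<\infty$ be the supremum of $\int(|f|^2/X')^{(1-\gamma)K}$ over all sums $f$ of integer length $X'\le X$ with coefficients bounded by $1$. Put $B_0=\lceil K\log3\lambda\rceil$ and choose a prime $p$ between $(kB_0)^{22L^2}$ and twice this number. Let $B\le B_0$ be the least natural number with $p^B\ge\min\{X,\lambda^K\}$.

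If $p^B\ge X$, then $g\le1$. Otherwise $p^B\ge\lambda^K$. The mean of $g$ is at most $1$. Its variance is at most $p^{-B}$, because a pair $n\ne n'$ is determined by $n-n'$ and $n^2-n'^2$. In both cases $\meas\{g>2\}\le\lambda^{-K}$.

The sum $f_\theta$ has at most $2pX/p^B$ terms, and the substitution $n\mapsto\xi+p^Bn$ induces a measure-preserving map of $\BT^k$. Thus $\int F_\theta^{(1-\gamma)K}\le(2p)^KS$, and Proposition \ref{prop:final} gives
$$
\meas\{|f|^2>\lambda X\}\le(\log3\lambda)^{K\omega}\lambda^{-K}(1+S).
$$
The same holds for all shorter sums. We may assume that $\omega$ is large, so that $(\log3\lambda)^\omega\le\lambda^{\gamma/2}$ for $\lambda\ge\lambda_0=\exp(\omega^2)$. Integration then yields
$$
S\le\lambda_0^K+\frac2\gamma\lambda_0^{-\gamma K/2}(1+S)\le\lambda_0^K+\frac{1+S}2.
$$
Hence $1+S\le4\exp(K\omega^2)$, and this factor can be absorbed because $\log3>1$.
\end{proof}

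From here on all coefficients are $1$. Integrating Theorem \ref{thm:large} over $1\le\lambda\le X$ gives
\begin{equation}
J_{s,k}(X)\le e^{k^2\omega}X^s\quad(s<K),\qquad J_{K,k}(X)\le(\log3X)^{k^2\omega}X^K.
\label{eq:sub}
\end{equation}
Here and below we use the inequality $(\log x)^A\le(A/\epsilon)^Ax^\epsilon$ for $x\ge1$.

For $s>K$ we need a dissection into arcs. Let $\Omega$ be the set of triples $(q,\vect a,\vect\beta)$ with $q\in\BN$, $\vect a\in(\BZ/q\BZ)^k$, $(q,a_1,\dots,a_k)=1$ and $\vect\beta\in\BR^k$, equipped with counting measure times Lebesgue measure. Let $\Omega(Q)$ be the part on which $q\le Q$ and all $|\beta_j|\le Q$. With $Q=X^{1/(20k)}$, the major arcs $\mathfrak M$ consist of the points $\alpha_j=a_j/q+\beta_jX^{-j}$ with $(q,\vect a,\vect\beta)\in\Omega(Q)$. The minor arcs are treated by Vinogradov's shifting argument, in which we keep track of $k$.

\begin{lem}
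There are absolute constants $c_1,C_1>0$ such that $|f(\al)|\le X^{1-c_1/k^4}$ whenever $\log X\ge k^{C_1}$ and $\al\notin\mathfrak M$.
\label{lem:minor}
\end{lem}

\begin{proof}
Suppose $|f(\al)|>\eta X$ with $\eta=X^{-c_1/k^4}$. Let $\alpha_j(y)=\sum_{i\ge j}\binom ij\alpha_iy^{i-j}$ be the coefficients of the shifted polynomial. For integers $0\le y\le\eta X/4$ we have $|f|>\eta X/4$ on the box with centre $\al(y)$ and sides $\eta X^{-j}/(15k)$. By \eqref{eq:sub}, the union of these boxes has measure at most $(4/\eta)^{2K}(\log3X)^{k^2\omega}X^{-K}$. If $C_1$ is large in terms of $c_1$, some point therefore lies in at least $X/Z$ boxes, where $4^k\le Z\le\eta^{-O(k^2)}$. So there is a set $\mathcal S$ of at least $X/Z$ integers in $[0,X]$ with
$$
\|\alpha_j(y)-\alpha_j(y')\|\le X^{-j}\qquad(y,y'\in\mathcal S,\ 1\le j\le k).
$$

Suppose that the numbers $\vartheta y$ with $y\in\mathcal S$ lie modulo $1$ in an interval of length $\epsilon\le1/(4Z)$. Two elements of $\mathcal S$ differ by some $1\le d\le2Z$, and $\zeta=\|d\vartheta\|\le\epsilon$. If $\zeta>0$, each class modulo $d$ contains at most $(\zeta X/d+2)\cdot2\epsilon/\zeta$ elements of $\mathcal S$. Hence $X/Z\le2\epsilon X+4d\epsilon/\zeta$, and so
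\begin{equation}
\|d\vartheta\|\le16\epsilon Z^2/X.
\label{eq:vino}
\end{equation}

Let $j\ge2$, and assume that $q\le R$ and $\|q\alpha_i\|\le RX^{-i}$ for all $i>j$. For $j=k$ this holds with $q=R=1$. Considering $q\alpha_{j-1}(y)$, we see that \eqref{eq:vino} applies to $\vartheta=jq\alpha_j$ with $\epsilon=Z^2RX^{1-j}$. The assumption thus holds for $j-1$, with $djq$ and $Z^6R$ in place of $q$ and $R$. If $c_1$ is small, then $\epsilon\le1/(4Z)$ throughout, and we reach $j=1$ with $R\le Z^{6k}$. Partial summation in each class modulo $q$ now gives $\eta X\ll kR^2\|q\alpha_1\|^{-1}$. Altogether $q$ and all $X^j\|q\alpha_j\|$ are at most $Z^{O(k)}\le X^{O(c_1/k)}\le Q$, which means that $\al\in\mathfrak M$.
\end{proof}

As in \cite{Steiner}, let $I_{s,k,l}(\vect n;X)$ count the solutions of
$$
x_1^j+\dots+x_l^j-x_{l+1}^j-\dots-x_s^j=n_j\quad(j=1,\dots,k)
$$
in integers $1\le x_i\le X$. Put
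$$
S(q,\vect a)=\frac1q\sum_{x=1}^qe\Bigl(\sum_j\frac{a_jx^j}q\Bigr),\qquad I(\vect\beta)=\int_0^1e\Bigl(\sum_j\beta_jx^j\Bigr)dx,
$$
and define the singular series and the singular integral by
$$
\mathfrak S=\sum_{q,\vect a}S(q,\vect a)^l\,\overline{S(q,\vect a)}^{\,s-l}e\Bigl(-\frac{\vect a\cdot\vect n}q\Bigr),\qquad
\mathfrak J=\int_{\BR^k}I(\vect\beta)^l\,\overline{I(\vect\beta)}^{\,s-l}e\Bigl(-\sum_j\frac{\beta_jn_j}{X^j}\Bigr)d\vect\beta,
$$
where $q$ and $\vect a$ range as in $\Omega$. The following was obtained in \cite{Steiner} for $s\ge5k^2+2k$ and $X\ge s^{10}$, with the constant in \eqref{eq:steiner} and an unspecified power saving.

\begin{thm}
Let $k\ge4$, $s>k(k+1)$, $0\le l\le s$ and $X\ge s^2$. Then $|\mathfrak S\mathfrak J|\le e^{k^2\omega}$ and
$$
\left|I_{s,k,l}(\vect n;X)-\mathfrak S\mathfrak JX^{s-K}\right|\le e^{k^2\omega}X^{s-K-\delta},
$$
where $\delta=k^{-C_2}$ with an absolute constant $C_2$.
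\label{thm:asym}
\end{thm}

\begin{proof}
Write $\Theta=S(q,\vect a)I(\vect\beta)$. For $Q\ge2$ the major arcs are disjoint, and $\Omega(Q)$ has measure at most $Q^{4k}$. On $\mathfrak M$ partial summation gives $f/X=\Theta+O(kQ^2/X)$. Applying \eqref{eq:sub} with $Q^{20k}$ in place of $X$, we deduce that
$$
\int_{\Omega(Q)}|\Theta|^{2K}\le(\log3Q)^{k^2\omega}\qquad\text{for every }Q\ge2.
$$
Nechaev \cite{Nechaev} proved $|S(q,\vect a)|\le e^{5k^2/\log k}q^{-1/k}$, and Vinogradov's bound $|I(\vect\beta)|\le32(\max_j|\beta_j|)^{-1/k}$ can be found in \cite[Chapter 1]{ACK}. Thus $|\Theta|\le e^{O(k^2)}Q^{-1/k}$ outside $\Omega(Q)$. As $|\Theta|\le1$ and $s\ge2K+1$, dyadic summation gives
$$
\int_{\Omega\setminus\Omega(Q)}|\Theta|^s\le e^{k^2\omega}Q^{-1/(2k)}.
$$
Taking $Q=2$ shows that $\mathfrak S$ and $\mathfrak J$ converge absolutely and that $|\mathfrak S\mathfrak J|\le e^{k^2\omega}$.

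If $\log X\le k^{C_1}$, then $I_{s,k,l}(\vect n;X)\le X^{s-2K}J_{K,k}(X)\le e^{k^2\omega}X^{s-K}$. Since $X^\delta\le3$ for $C_2\ge C_1$, there is nothing more to prove. Otherwise the minor arcs contribute at most $(\log3X)^{k^2\omega}X^{s-K-c_1/k^4}$, by Lemma \ref{lem:minor} and \eqref{eq:sub}. The major arcs contribute
$$
X^{s-K}\Bigl(\mathfrak S\mathfrak J+O\bigl(e^{k^2\omega}Q^{-1/(2k)}+skQ^{4k+2}/X\bigr)\Bigr),
$$
and $sQ^{4k+2}\le X^{3/4}$. The theorem follows.
\end{proof}

In view of \eqref{eq:sub} and $|f|\le X$, it remains to prove Theorem \ref{thm:main} for $s=K+1$. If $X\ge(2K+2)^2$, this is Theorem \ref{thm:asym} applied to $I_{2K+2,k,K+1}(\vect0;X)$. For smaller $X$ it follows from the second bound in \eqref{eq:sub}.

\end{document}
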